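# Exponentially accurate quantum geometry of integrable systems

Claude

*Autonomous unpublished manuscript*

**Abstract.** Karasev showed that, in regular domains, a quantum integrable system is equivalent to a deformed classical one up to $O(\hbar^\infty)$. For analytic systems on $\mathbb R^{2n}$, with any $n$, we prove this with error $O(e^{-c/\hbar})$ and for times up to $e^{c/\hbar}$. Both scales are optimal. Our description of the spectrum and the dynamics includes elliptic singularities and disconnected fibres. For connected fibres the quantization rule can be made exact, and the evolution formula then holds for all times. The proof rests on a closed formula for the quantum actions to all orders.

## 1. Known results and what is new

Let $\hat H_1,\dots,\hat H_n$ be commuting semiclassical operators. Karasev [K] deforms the symplectic form and the Liouville tori of the classical limit. His $\hbar$-equidistant deformed tori give points of the spectrum up to $O(\hbar^\infty)$ and describe the evolution for times $O(\hbar^{-\infty})$. The deformation is constructed inductively. His quantization rule contains a constant vector that is identified explicitly only up to $O(\hbar^2)$.

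The best related results known to me are these.

* **Any dimension.** The joint Bohr–Sommerfeld rules hold up to $O(\hbar^\infty)$, by Colin de Verdière [CdV1], Charbonnel [Ch] and Vũ Ngọc [V1, V2].
* **One degree of freedom.** For analytic symbols the error is $O(e^{-c/\hbar})$. This is due to Duraffour [Du] and Deleporte–Le Floch [DL] at regular energies, and to Hitrik–Zworski [HZ] and Réguer [R] at elliptic points. See also the survey [V3, §9].
* **Diophantine tori.** Popov [P] constructs quasimodes with Gevrey-type errors on KAM tori. Graffi–Paul [GP] obtain an exact quantization formula for a special class of perturbations of a linear Diophantine flow.
* **Higher corrections.** Colin de Verdière [CdV2] gives formulas to all orders for $n=1$. Cargo, Gracia-Saz and Littlejohn [CGL] obtain corrections for general $n$ from a normal form at a stable equilibrium.

To my knowledge, the following are new for $n\ge2$.

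1. A non-recursive formula for the quantum actions to all orders, including the constants, with the bound $C^{k+1}k!$ on the $k$-th coefficient (Theorem 1).
2. The joint spectrum, with multiplicities, up to $O(e^{-c/\hbar})$, and the evolution for exponentially long times (Theorem 2). No Diophantine, twist or separability condition is needed.
3. For connected fibres, an exact analytic quantization rule and an evolution formula whose error is exponentially small uniformly in time (Theorem 3).

We treat Weyl quantization on $\mathbb R^{2n}$, as in [K, §§2–3]. General star products and hyperbolic or focus-focus fibres are not treated.

## 2. Statements

### 2.1 Hypotheses

Write $z=(q,p)\in\mathbb R^{2n}$, $\hat a$ for Weyl quantization, and $*$ for the formal Moyal product. Put
$$[a,b]_*=\tfrac i\hbar(a*b-b*a)=\{a,b\}+O(\hbar^2).$$
The coefficient of $\hbar^k$ in a series $a$ is denoted $a^{(k)}$.

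Call $P(z;\hbar)$ *admissible* if it is smooth in $\hbar\in[0,1]$, holomorphic in a strip $|\operatorname{Im}z|<r_0$, and satisfies there
$$|\partial_\hbar^kP|\le C^{k+1}k!^2\langle z\rangle^{M_0}\qquad(k\ge0)$$
for some integer $M_0\ge 0$. Polynomials in $(z,\hbar)$ are examples. In formal identities, $P$ stands for its Taylor series in $\hbar$.

Fix $E_\circ\in\mathbb R^n$ and assume the following.

**(A)** The symbols $H_1,\dots,H_n$ are real and admissible. The operators $\hat H_j$ have strongly commuting self-adjoint extensions from Schwartz space.

**(B)** There are an order function $\mathfrak m\ge1$ and a set of indices $J$ such that $H_j$ and $\partial_\hbar H_j$ are bounded in the symbol class $S(\mathfrak m)$ for $j\in J$, and $\sum_{j\in J}|H_j^{(0)}-E_{\circ j}|\ge c\,\mathfrak m$ outside a compact set.

**(C)** The fibre $\{H^{(0)}=E_\circ\}$ has components $\Lambda^1,\dots,\Lambda^\kappa$. Near each component $\Lambda$ there are real-analytic symplectic coordinates
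$$(\tau_l,s_l)_{l\le r}\in\mathbb T^r\times\mathbb R^r,\qquad (w_l)_{l>r}\in\mathbb C^{n-r},\quad w_l=\sqrt{s_l}\,e^{i\tau_l},$$
with $\{s_j,\tau_l\}=\delta_{jl}$. In them $\Lambda=\{s=x_\circ\}$, where $x_{\circ l}=0$ for $l>r$, and $H^{(0)}=f^{(0)}(s)$ for a local analytic diffeomorphism $f^{(0)}$.

At a regular value, (C) holds with $r=n$ by the Liouville–Arnold theorem. The case $r<n$ is the normal form of a nondegenerate elliptic singularity.

We normalize $s_l=\frac1{2\pi}\oint p\,dq$, integrated over the orbit of $s_l$. Let $\mu_l\in\{0,\frac12\}$ be a quarter of the Maslov index of this cycle on the nearby regular tori, modulo 1. Thus $\mu_l=\frac12$ for $l>r$. Put $\mathcal N=\mathbb Z^r\times\mathbb Z_{\ge0}^{n-r}$. A superscript $\nu$ indicates the component when necessary.

### 2.2 The quantum actions

A series $a$ is an *analytic symbol* near a compact set if its coefficients are holomorphic on a common complex neighbourhood of that set and $|a^{(k)}|\le C^{k+1}k!$ there [S]. A family is *bounded* if the neighbourhood and $C$ are uniform. Let $\mathcal A$ be the space of analytic symbols near $\Lambda$.

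For $\beta\in\mathbb Z_{\ge0}^n$ put
$$P_\beta(z)=\big((H_1-E_1)^{*\beta_1}*\cdots*(H_n-E_n)^{*\beta_n}\big)(z)\Big|_{E=H^{(0)}(z)}.$$
Let $g^{(0)}$ be the inverse of $f^{(0)}$. Let $\langle a\rangle(E)$ be the average of $a$ over the torus $s=g^{(0)}(E)$. Define
$$\rho[A]=\sum_\beta\frac{(-\partial_E)^\beta}{\beta!}\Big(\det dg^{(0)}\,\langle AP_\beta\rangle\Big),\qquad D=\hbar\partial_\hbar+\tfrac12z\cdot\partial_z .$$
The sum is finite at each order in $\hbar$ (see §3).

On the regular tori near $\Lambda$, form the matrix $\mathsf M_{jl}=\rho\big[[H_j,\tau_l]_*\big]$ and the vector $\mathsf v_j=\rho[DH_j]$. Define $g=\sum\hbar^kg^{(k)}$ by
$$g^{(1)}=-dg^{(0)}\langle H^{(1)}\rangle,\qquad g^{(k)}=\frac{(\mathsf M^{-1}\mathsf v)^{(k)}}{1-k}\quad(k\ge2).\tag{1}$$

Below, $\varphi(H)_*$ is the $*$-composite function, recalled in (3).

**Theorem 1.** *The series $g$ extends to an analytic symbol near $E_\circ$, with real coefficients. The quantum actions $S=g(H)_*$ belong to $\mathcal A$, and each derivation $[S_l,\cdot]_*$ generates a $2\pi$-periodic group.*

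*If $r=n$, there are real quantum angles $\Theta_l\in\tau_l+\hbar\mathcal A$ with*
$$[S_j,S_l]_*=[\Theta_j,\Theta_l]_*=0,\qquad [S_j,\Theta_l]_*=\delta_{jl}.$$

### 2.3 Spectrum and dynamics

For a sufficiently small fixed $\epsilon>0$, put
$$K=\lfloor\epsilon/\hbar\rfloor,\qquad a_\hbar=\sum_{k<K}\hbar^ka^{(k)}.$$
The one exception is $f_\hbar$, which denotes the inverse map of $g_\hbar$.

For $r=n$, the form $dS_\hbar\wedge d\Theta_\hbar$ and the functions $f_\hbar(S_\hbar)$ define a real-analytic classical integrable system. It realizes Karasev's deformation [K, (4.12)–(4.16)].

For $A\in\mathcal A$ let $\operatorname{Op}(A)=\widehat{\chi A_\hbar}$. Here $\chi$ is a cutoff equal to 1 near $\Lambda$, specified in §5.

**Theorem 2.** *There are a neighbourhood $U_0$ of $E_\circ$ and $c>0$ such that the following hold for small $\hbar$.*

*(a) Put $E_N^\nu=f^\nu_\hbar(\hbar(N+\mu^\nu))$ for $N\in\mathcal N^\nu$. There is a bijection between a set of pairs $(\nu,N)$, containing all those with $E^\nu_N\in U_0$, and a set of joint eigenvalues counted with multiplicity, containing all those in $U_0$. The eigenvalue labelled $(\nu,N)$ equals*
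$$E_N^\nu+O(e^{-c/\hbar}).$$

*(b) Fix a component and $A\in\mathcal A$; the choices of $\chi,U_0,\epsilon,c$ may depend on $A$. Let $A_{[m]}$, $m\in\mathbb Z^n$, be the Fourier components of $A$ for the torus action generated by $S$. Let $\Pi=1_{U_0}(\hat H)$, and put $\hat x=g_\hbar(\hat H)$ on its range. Then, in operator norm and for all $t\in\mathbb R^n$,*
$$e^{it\cdot\hat H/\hbar}\operatorname{Op}(A)e^{-it\cdot\hat H/\hbar}\Pi=\sum_{|m|\le K}\operatorname{Op}(A_{[m]})\,e^{it\cdot(f_\hbar(\hat x+\hbar m)-f_\hbar(\hat x))/\hbar}\,\Pi+O\big((1+|t|)e^{-c/\hbar}\big).\tag{2}$$

Formula (2) is the counterpart of [K, (3.13)–(3.14)]. For $A=\varphi(S)_*$ only $m=0$ occurs. So the quantum actions, and the population of each family of tori, are conserved up to exponentially small errors for $|t|\le e^{c/(2\hbar)}$.

**Theorem 3.** *Suppose $\kappa=1$. There is a real map $f_\hbar^\sharp$, holomorphic and equal to $f_\hbar+O(e^{-c/\hbar})$ on an $\hbar$-independent complex neighbourhood of $x_\circ$, with the following properties after shrinking $U_0$.*

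* *The joint spectrum in $U_0$ is simple and is exactly $U_0\cap f^\sharp_\hbar(\hbar(\mathcal N+\mu))$.*
* *With $f^\sharp_\hbar$ and its inverse in place of $f_\hbar$ and $g_\hbar$, formula (2) holds with error $O(e^{-c/\hbar})$ uniformly for $t\in\mathbb R^n$.*

For $r=n$, the values of the classical Hamiltonians $f^\sharp_\hbar(S_\hbar)$ on the tori $S_\hbar=\hbar(N+\mu)$ are therefore exactly the joint eigenvalues. Unlike $g$, the map $f^\sharp_\hbar$ is not canonical.

Section 7 shows that the scales in Theorem 2 are optimal and that (1) remains valid for smooth symbols.

### 2.4 Results used

We use the ordinary semiclassical calculus [Z] and the smooth Bohr–Sommerfeld theorem [V1; V2, Ch. 5], in the following form.

**(BS)** Near a regular Liouville torus there is a smooth symbol $G_\hbar=g^{(0)}+\hbar g^{(1)}+O(\hbar^2)$ with this property. Let $E=E(\hbar)$ be close to the energy of the torus, with $\hbar$ ranging over any set accumulating at 0. The system $(\hat H-E)v=O(\hbar^\infty)$ has a normalized solution microlocalized near the torus if and only if $G_\hbar(E)\in\hbar(\mathbb Z^n+\mu)+O(\hbar^\infty)$. The solution is unique up to a phase and $O(\hbar^\infty)$.

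A quantity is *negligible* if it is $O(e^{-c/\hbar})$ for some $c>0$, uniformly in the parameters involved. We write $\approx$ for equality up to a negligible term.

## 3. Analytic symbols

**Lemma 1.** *Pointwise products and compositions of analytic symbols are analytic symbols. So are their inverses, as matrices or as maps, when the leading term is invertible. For small $\epsilon$, truncation commutes with these operations up to negligible errors.*

*Proof.* For complex $|h|\le\delta/K$ with $\delta$ small, we have $\sum_{k<K}h^ka^{(k)}=a^{(0)}+O(h)$, uniformly in $K$. Apply the operation to these polynomials. The result is uniformly bounded and holomorphic in $|h|\le\delta/K$, and it agrees with the formal result modulo $h^K$.

Cauchy's inequality bounds its coefficient of order $K-1$ by $C(K/\delta)^{K-1}$. As $K$ is arbitrary, the formal result is an analytic symbol. If $\epsilon\le\delta/2$, the Taylor remainder of order $K$ at $h=\hbar$ is $O(2^{-K})$. ∎

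**Lemma 2.** *If $a_1,\dots,a_d$ belong to a bounded family of analytic symbols, then $|(a_1*\cdots*a_d)^{(k)}|\le C^{d+k}k!$ on a smaller neighbourhood independent of $d$ and $k$.*

*Proof.* First let the factors be independent of $\hbar$, with $|\partial^\alpha a_i|\le C\alpha!\,\delta^{-|\alpha|}$. Their product is $\exp(\frac\hbar{2i}\sum_{i<j}\{\,,\}_{ij})(a_1\otimes\dots\otimes a_d)$ restricted to the diagonal. The operator $\sum_{i<j}\{\,,\}_{ij}$ is dominated coefficientwise by the square of the sum of all $2nd$ partial derivatives. Hence the $k$-th coefficient is at most
$$\frac{C^d}{k!}\,\partial_y^{2k}(1-y/\delta)^{-2nd}\Big|_{y=0}=C^d\delta^{-2k}\frac{(2k)!}{k!}\binom{2nd+2k-1}{2k}\le C_1^{d+k}k!.$$
In general, expand the factors in $\hbar$ and use $\sum_{k_0+\dots+k_d=k}k_0!\cdots k_d!\le2^{k+d}k!$. ∎

By (A), the series $H_j$ commute under $*$. We use the standard formal functional calculus (cf. [C, CdV2]):
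$$\varphi(H)_*=\sum_\beta\frac{(\partial^\beta\varphi)(H^{(0)})}{\beta!}\,P_\beta.\tag{3}$$
In a nonzero term of $P_\beta$, each factor is either differentiated or contributes a positive power of $\hbar$. Hence $P^{(k)}_\beta=0$ for $|\beta|>2k$.

For polynomial $\varphi$, Taylor's formula shows that (3) is the corresponding $*$-polynomial. Each derivative of each coefficient of (3) at a point depends on only a finite jet of $\varphi$. So the product, composition, chain and intertwining rules extend from polynomials to all smooth $\varphi$. We call this the *finite-jet argument*.

Lemma 2 gives $|P_\beta^{(k)}|\le C^{k+1}k!$. By Cauchy's inequality, the operator $\partial^\beta/\beta!$ costs only a factor $C^{|\beta|}\le C^{2k}$. This proves:

**Lemma 3.** *The maps $\varphi\mapsto\varphi(H)_*$ and $A\mapsto\rho[A]$ send bounded families of analytic symbols to bounded families. For $\rho$, we take symbols near a compact torus-invariant set.* ∎

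## 4. Proof of Theorem 1

Complexify the coordinates in (C), treating $w_l$ and $\bar w_l$ as independent. For small $\sigma$ let
$$X_\sigma=\{|\operatorname{Im}\tau_l|<\sigma,\ |s_l-x_{\circ l}|<\sigma^2\ (l\le r);\quad |w_l|,|\bar w_l|<\sigma\ (l>r)\}.$$
This set retracts onto $\Lambda$ and is invariant under the real torus. By Laurent expansion, its invariant holomorphic functions are exactly the holomorphic functions of $s$ on the polydisc $|s_l-x_{\circ l}|<\sigma^2$.

We construct $g$ abstractly and then show that it satisfies (1).

### 4.1 Formal periodicity

Let $g=g^{(0)}+O(\hbar)$ be a real formal series with holomorphic coefficients, and put $S=g(H)_*$. Define the automorphisms $\alpha_t=\exp[t\cdot S,\cdot]_*$ by the Dyson expansion around the classical flow. Each is the classical pullback composed with a series of differential operators.

Suppose $\alpha_{2\pi e_l}=1+\hbar^kY+O(\hbar^{k+1})$ with $k\ge1$. Then $Y$ is a derivation of both the pointwise product and the Poisson bracket, so it is a symplectic vector field. It annihilates $s$, because $\alpha_t$ fixes $S$. Its associated closed 1-form therefore vanishes on the orbit $\Lambda$, and is exact on $X_\sigma$. Thus $Y=\{y(H^{(0)}),\cdot\}$ for a real holomorphic function $y$. Replacing $g_l$ by $g_l-\hbar^ky/2\pi$ removes $Y$.

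By induction we obtain $g$ with $\alpha_{2\pi e_l}=1$ for every $l$. We remain free to add constant series to $g$.

At first order, periodicity says that the average of $S^{(1)}_l$ over the $l$-th circle is constant. We choose the constants so that
$$\langle S^{(1)}\rangle=0.\tag{4}$$
Since $S^{(1)}=g^{(1)}(H^{(0)})+dg^{(0)}(H^{(0)})H^{(1)}$, this gives the value of $g^{(1)}$ in (1).

### 4.2 The frequency formula

The use of the trace here follows the one-dimensional idea of [CdV2]. Work on the real regular tori near $\Lambda$. For $\varphi$ smooth and compactly supported in their energies, integration by parts gives
$$\int A*\varphi(H)_*\,dz=\int A\,\varphi(H)_*\,dz=\pm(2\pi)^n\int\varphi\,\rho[A]\,dE.$$
Put $\mathbb E[A]=\rho[A]/\rho[1]$. Since the integral is a trace for $*$,
$$\mathbb E[A*\psi(H)_*]=\mathbb E[\psi(H)_**A]=\psi\,\mathbb E[A].\tag{5}$$
In particular, $\mathbb E$ annihilates commutators with $H$ and $S$, so $\mathbb E\circ\alpha_t=\mathbb E$.

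The series $[H_j,\tau_l]_*$ is single-valued. Put $\Omega_{jl}=\mathbb E\big[[H_j,\tau_l]_*\big]$. The Leibniz rule, (5) and the finite-jet argument give
$$\mathbb E\big[[\psi(H)_*,\tau_l]_*\big]=\sum_j\partial_j\psi\;\Omega_{jl}.$$
On the universal cover of the regular region, $\alpha_{2\pi e_j}$ is a deck translation. Hence
$$\int_0^{2\pi}\alpha_{te_j}[S_j,\tau_l]_*\,dt=\alpha_{2\pi e_j}\tau_l-\tau_l=2\pi\delta_{jl}.$$
Applying $\mathbb E$, we obtain
$$dg\;\Omega=I.\tag{6}$$

The forms $d\tau_l$ are holomorphic where $\prod_{l>r}s_l\ne0$, and (6) extends to this set by analytic continuation. Apply Lemma 2 to local branches of $\tau_l$, and then Lemmas 3 and 1. This shows that $\Omega$ is an analytic symbol near the distinguished boundary $\{|s_l-x_{\circ l}|=\sigma^2/4\text{ for all }l\}$.

By (6), the coefficients of $\Omega$ are holomorphic on the whole polydisc. The maximum principle carries the factorial bounds to its interior. Thus $dg=\Omega^{-1}$ is an analytic symbol near $E_\circ$.

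For now, choose $g^{(k)}(E_\circ)=0$ for $k\ge2$. Then $g$, its formal inverse $f$, and $S$ are analytic symbols, and $H=f(S)_*$.

We also note:
$$A\in\mathcal A,\quad [S,A]_*=0\quad\Longrightarrow\quad A=\varphi(H)_*\ \text{ with $\varphi$ an analytic symbol}.\tag{7}$$
Indeed, the leading coefficient of $A$ is invariant, so a formal $\varphi$ exists by induction. By (5) it equals $\mathbb E[A]$, which is an analytic symbol.

### 4.3 Fourier components

**Lemma 4.** *For $A\in\mathcal A$, put $A_{[m]}=(2\pi)^{-n}\int_{\mathbb T^n}e^{-im\cdot t}\alpha_tA\,dt$. There is $a>0$ such that the family $e^{a|m|}A_{[m]}$ is bounded in $\mathcal A$. Moreover $A=\sum_m A_{[m]}$.*

*Proof.* It suffices to bound $\alpha_tA$ for $\operatorname{Re}t$ bounded and $\operatorname{Im}t$ small, and then shift the contour. Shrink $\sigma$ so that $S$ and $A$ satisfy their bounds on $X_\sigma$. Write
$$[t\cdot S,\cdot]_*=\{t\cdot s,\cdot\}+\sum_{k\ge1}\hbar^kR_k.$$
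The operator $R_k$ is a sum of Moyal terms of order $j\le k+1$ involving $S^{(k+1-j)}$. Let $\|\cdot\|_{\sigma'}$ be the supremum on $X_{\sigma'}$. For $\sigma/4\le\sigma'-\delta<\sigma'\le\sigma/2$, Cauchy's inequality gives
$$\|R_kb\|_{\sigma'-\delta}\le C^k\sum_{j\le k+1}(k+1-j)!\,j!\,\delta^{-j}\|b\|_{\sigma'}\le C_1^k\Big(\frac{k+1}\delta\Big)^{k+1}\|b\|_{\sigma'}.$$

Consider a Dyson term containing $R_{k_1},\dots,R_{k_d}$, where $k=\sum k_i\ge d$. Use $\delta_i=\frac\sigma8\frac{k_i+1}{k+d}$ for its $i$-th factor. The intervening classical flows do not increase suprema, and together they shrink the radius by $O(|\operatorname{Im}t|)\le\sigma/8$. The time simplex has volume $1/d!$. So the term has norm at most
$$C^k(k+d)^{k+d}/d!\le C_2^k\,k!.$$
There are at most $2^k$ such terms of order $\hbar^k$, which proves the bound. ∎

We have $S*A_{[m]}=A_{[m]}*(S+\hbar m)$. Consequently
$$H*A_{[m]}=A_{[m]}*F_m(H)_*,\qquad F_m=f(g+\hbar m).\tag{8}$$

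Put $w_l=e^{i\tau_l}$ for $l\le r$. For every $l$, define the ladder symbol
$$W_l=(w_l)_{[e_l]}=w_l+O(\hbar).$$
Its conjugate $\bar W_l$ has weight $-e_l$. These symbols can be cancelled in $*$-identities, since their leading terms are not zero divisors.

### 4.4 The Euler identity

The operator $D$ is a derivation of $*$. Applying it to $S_j*S_l=S_l*S_j$ gives $m_j(DS_l)_{[m]}=m_l(DS_j)_{[m]}$. Therefore
$$B=\sum_{m\ne0}\frac{m\cdot(DS)_{[m]}}{i|m|^2}\in\mathcal A$$
satisfies $[S_l,B]_*=DS_l-(DS_l)_{[0]}$.

Let $D'=D-[\cdot,B]_*$. By (7), $D'S=S+\gamma(S)_*$ for an analytic symbol $\gamma$. Apply $D'$ to
$$S_l*W_j-W_j*S_l=\hbar\delta_{jl}W_j$$
and take the component of weight $e_j$. The terms containing $D'W_j$ cancel, and we find that $\gamma_l(S)_*$ commutes with $W_j$. Thus $\gamma(x+\hbar e_j)=\gamma(x)$ for all $j$. By induction on the order, every coefficient of $\gamma$ is constant.

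We claim that $\gamma^{(0)}=\gamma^{(1)}=0$. Put $Z=\frac12z\cdot\partial_z-\{\cdot,B^{(0)}\}$. At order zero, $Zs=s+\gamma^{(0)}$. Averaging gives
$$\langle Zs_l\rangle=\frac1{4\pi}\oint(p\,dq-q\,dp)=s_l,$$
so $\gamma^{(0)}=0$. The identity $Z\{a,b\}=\{Za,b\}+\{a,Zb\}-\{a,b\}$ now shows that $Z$ commutes with each $\{s_l,\cdot\}$, and hence with averaging. At order one,
$$\gamma^{(1)}=ZS^{(1)}-\{s,B^{(1)}\}.$$
Its average vanishes by (4), proving the claim.

Add to $g$ the constant analytic symbol $\sum_{k\ge2}\hbar^k\gamma^{(k)}/(1-k)$. This leaves $\alpha_t$ and $B$ unchanged and achieves $D'S=S$. Apply the chain rule to $H=f(S)_*$ and then to $S=g(H)_*$. For an analytic symbol $V$, we obtain
$$DH=V(H)_*+[H,B]_*,\qquad g=\hbar\partial_\hbar g+dg\,V.\tag{9}$$
By (5), $V=\mathbb E[DH]$. Together with (6), this gives
$$(1-\hbar\partial_\hbar)g=\Omega^{-1}V=\mathsf M^{-1}\mathsf v,$$
which is (1).

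### 4.5 Quantum angles

Let $r=n$. The series $\alpha_t\tau_l-t_l$ is periodic in $t$. By the proof of Lemma 4,
$$\alpha_t\tau_l-\tau_l=\int_0^1\alpha_{yt}[t\cdot S,\tau_l]_*\,dy$$
is bounded in $\mathcal A$ for bounded real $t$. So the average $\Theta'_l$ of $\alpha_t\tau_l-t_l$ lies in $\tau_l+\hbar\mathcal A$. It satisfies $\alpha_t\Theta'=\Theta'+t$, hence $[S_j,\Theta'_l]_*=\delta_{jl}$.

By the Jacobi identity and (7), $[\Theta_j',\Theta_l']_*=\Phi_{jl}(S)_*$, where $\Phi=O(\hbar)$ is a real closed 2-form and an analytic symbol. The radial Poincaré formula gives a real analytic symbol $\psi=O(\hbar)$ with $\partial_j\psi_l-\partial_l\psi_j=\Phi_{jl}$. Then $\Theta_l=\Theta_l'+\psi_l(S)_*$ has the required properties. ∎

## 5. From symbols to operators

### 5.1 Cutoffs and eigenfunctions

Choose disjoint small neighbourhoods of the $\Lambda^\nu$, within the domains of the symbols under consideration. In each, convolve a fixed smooth cutoff with $2K$ mollifiers of width $\delta/K$, with $\delta$ small. This gives the usual Ehrenpreis cutoffs $\chi=\chi^\nu$. They are bounded in $C_c^\infty$ uniformly in $K$, equal 1 on a fixed neighbourhood of $\Lambda$, and satisfy
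$$|\partial^\alpha\chi|\le(CK)^{|\alpha|}\qquad(|\alpha|\le2K).$$
They are locally constant outside a fixed compact set $T$ disjoint from the fibre.

Next choose a small ball $U$ around $E_\circ$ such that $(H^{(0)})^{-1}(\bar U)$ avoids $T$ and lies in $\bigcup_\nu\{\chi^\nu=1\}$. The parameter $\epsilon$ is chosen last.

By (B), there are $\psi\in C_c^\infty$ and uniformly bounded operators $\hat b_j$ with
$$1-\hat\psi=\sum_{j\in J}\hat b_j(\hat H_j-E_{\circ j})+O(\hbar).$$
For small $U$, this gives $\|\hat\psi u\|\ge\frac12\|u\|$ on the range of $1_U(\hat H)$. That range therefore has dimension at most $4\|\hat\psi\|_{HS}^2=O(\hbar^{-n})$.

Fix an orthonormal basis $\mathcal B$ of this range, consisting of joint eigenfunctions $u$ with eigenvalues $E_u$. Write $A\cdot u=\operatorname{Op}(A)u$.

By the elliptic parametrix construction, each $u\in\mathcal B$ is microlocalized on $\{H^{(0)}=E_u\}$. The symbols $\chi A_\hbar$ are bounded in $C_c^\infty$. The ordinary calculus thus gives, uniformly and modulo $O(\hbar^\infty)$,
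$$\hat\chi(A\cdot u)=A\cdot u,\qquad\|A\cdot u\|\le C\|\hat\chi u\|,\qquad\|A\cdot u\|^2=\langle(\bar A*A)\cdot u,\hat\chi u\rangle,\tag{10}$$
$$\sum_\nu\hat\chi^\nu u=u,\qquad\sum_\nu\|\hat\chi^\nu u\|^2=1.\tag{11}$$

### 5.2 Exponential estimates

Call a $K$-dependent formal series $a$ *tame* if its coefficients are supported in a fixed compact set and
$$|\partial^\alpha a^{(k)}|\le C(CK)^{|\alpha|+k}\qquad(|\alpha|+k\le2K).$$

**Lemma 5.** *(i) Pointwise and $*$-products of a tame series with an analytic symbol defined near that compact set are tame.*

*(ii) If $a$ is tame, $P$ is admissible and $\epsilon$ is small, then $\hat P\,\widehat{a_\hbar}\approx\widehat{(P*a)_\hbar}$ and $\widehat{a_\hbar}\,\hat P\approx\widehat{(a*P)_\hbar}$ in operator norm.*

*Proof.* (i) The derivative $\partial^\alpha(a*b)^{(k)}$ is a sum of at most $C^{|\alpha|+k}$ terms, each bounded by
$$\frac1{\gamma!}\,|\partial^{\alpha'+\gamma}a^{(i)}|\,|\partial^{\alpha''+\gamma'}b^{(j)}|.$$
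Here $\alpha'+\alpha''=\alpha$, $i+j+|\gamma|=k$, and $\gamma'$ is a permutation of $\gamma$. Now use $(\alpha''+\gamma')!/\gamma!\le2^{|\alpha''|+|\gamma|}\alpha''!$ and $\alpha''!\,j!\le(2K)^{|\alpha''|+j}$. The pointwise product consists of the terms with $\gamma=0$.

(ii) Let $\mathcal F$ be the Fourier transform and $\mathsf J$ the symplectic matrix, with the appropriate sign. The exact Weyl symbol of $\hat P\,\widehat{a^{(k)}}$ is
$$(2\pi)^{-2n}\int e^{iz\cdot\zeta}P(z+\hbar\mathsf J\zeta/2;\hbar)\,\mathcal Fa^{(k)}(\zeta)\,d\zeta.$$
Expand in $\hbar$, with integral remainder of order $K-k$. After multiplication by $\hbar^k$ and summation over $k<K$, the Taylor polynomials give exactly $(P*a)_\hbar$.

The remainder is $\hbar^K$ times a sum of at most $C^K$ terms, indexed by $i+|\gamma|+k=K$. Each is an average over $y\in[0,1]$ of Fourier integrals with amplitude
$$\frac{(\partial_\hbar^i\partial_z^\gamma P)(z+y\hbar\mathsf J\zeta/2;y\hbar)}{i!\,\gamma!}\ \cdot\ (\mathsf J\zeta/2)^\gamma\,\mathcal Fa^{(k)}(\zeta).$$
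Let $d=M_0+2n+1$. The two factors, and their $\zeta$-derivatives of order at most $d$, are bounded respectively by
$$C^Ki!\,\langle z\rangle^{M_0}\langle\zeta\rangle^{M_0}\qquad\text{and}\qquad C(CK)^{k+|\gamma|+d}\langle\zeta\rangle^{-d}.$$
Integrating by parts $d$ times bounds the remainder by
$$K^d(C\hbar K)^K\langle z\rangle^{-2n-1},$$
with $C$ independent of $\epsilon$. If $C\epsilon<1$, its quantization has negligible Hilbert–Schmidt norm. The other assertion follows by taking adjoints. ∎

**Lemma 6.** *Let $u\in\mathcal B$, let $P$ be admissible, and let $A$ and $\varphi$ range over bounded families of analytic symbols. Then*
$$\hat P(A\cdot u)\approx(P*A)\cdot u,\qquad(A*\varphi(H)_*)\cdot u\approx\varphi_\hbar(E_u)\,A\cdot u.$$

*Proof.* Write $E=E_u$. We first show that $\widehat{a_\hbar}u\approx0$ for every tame $a$ supported in $T$. The functions
$$\psi_j(y)=\frac{y_j-E_j}{\sum_i(y_i-E_i)^2}$$
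are holomorphic and uniformly bounded near $H^{(0)}(T)$. We have
$$a=\sum_j\big(a*\psi_j(H)_*\big)*(H_j-E_j).$$
The first factors are tame by Lemmas 3 and 5(i). Lemma 5(ii) and $(\hat H_j-E_j)u=0$ prove the claim.

The series $P*(\chi A)-\chi(P*A)$ is tame and supported in $T$. With Lemma 5(ii), this proves the first formula. The same argument on the right gives $(A*(H_j-E_j))\cdot u\approx0$.

Finally, write $\varphi(y)-\varphi(E)=\sum_j\varphi_j(y,E)(y_j-E_j)$ with bounded analytic symbols $\varphi_j$. Apply the last estimate to $A*\varphi_j(H,E)_*$ and use Lemma 1. ∎

## 6. Proof of Theorem 2

The ladder symbols will show that each component carries a lattice of eigenvalues. We then locate this lattice by varying $\hbar$.

Fix a component, and a small cube $Q$ centred at $x_\circ$ with $f^{(0)}(2Q)\subset U$. Put $x(u)=g_\hbar(E_u)$. Call $u\in\mathcal B$ *visible* if $\|\hat\chi u\|\ge\hbar^{n+2}$. Then
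$$\sum_{u\text{ not visible}}\|\hat\chi u\|^2=O(\hbar^4).\tag{12}$$

**Lemma 7.** *Suppose $\|v\|=1$, $\|\hat\chi v-v\|\le\hbar^n$ and $\|(\hat H-E)v\|\le\delta$, where the closed ball of radius $2\delta$ about $E$ lies in $U$. Then some visible $u$ has $|E_u-E|\le2\delta$.*

*Proof.* At least $3/4$ of the spectral measure of $v$ lies in that ball. So some $u\in\mathcal B$ with eigenvalue there has $|\langle v,u\rangle|\ge c\hbar^{n/2}$. On the other hand, $|\langle v,u\rangle|\le\|\hat\chi u\|+\hbar^n$. ∎

### Step 1. One cell

Fix $x^*$ in the interior of $\frac12Q$ with $x_l^*>0$ for $l>r$. The torus $s=x^*$ is regular. Choose $N^*\in\mathcal N$ with $\hbar(N^*+\mu)=x^*+O(\hbar)$. Let $v$ be the quasimode given by (BS) at $E^*=G_\hbar^{-1}(\hbar(N^*+\mu))$.

Let $\mathcal C$ be the set of visible $u$ with $|x(u)-\hbar(N^*+\mu)|_\infty\le\frac23\hbar$. For $u\in\mathcal C$, Lemma 6 shows that $\hat\chi u/\|\hat\chi u\|$ is a quasimode at $E_u$ with negligible error. It is microlocalized on the torus $s=x^*$. By (BS),
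$$E_u=E^*+O(\hbar^\infty),\qquad\hat\chi u=\langle u,v\rangle v+O(\hbar^\infty).$$
These estimates are uniform, because (BS) applies to every choice $u=u(\hbar)$. Parseval's identity for $v$ and (12) give
$$\sum_{u\in\mathcal C}\|\hat\chi u\|^2=1+O(\hbar^4).\tag{13}$$

The normalized vectors $\hat\chi u$, $u\in\mathcal C$, have mutual inner products of modulus $1+O(\hbar^\infty)$. By self-adjointness, the corresponding eigenvalues differ negligibly. Hence there is a vector $\lambda(\hbar)=\mu+O(\hbar)$ with
$$x(u)\approx\hbar(N^*+\lambda(\hbar))\qquad(u\in\mathcal C).$$

### Step 2. The lattice and its multiplicities

By (7), there are analytic symbols $\Gamma_l^\pm$ with
$$\bar W_l*W_l=\Gamma_l^+(S)_*,\qquad W_l*\bar W_l=\Gamma_l^-(S)_*.$$
Computing $W_l*\bar W_l*W_l$ in two ways gives
$$\Gamma_l^+(x)=\Gamma_l^-(x+\hbar e_l).\tag{14}$$

For $l\le r$ we have $\Gamma_l^\pm=1+O(\hbar)$. For $l>r$ the leading term is $x_l$. To find the next term at $x_l=0$, restrict the order-$\hbar$ identity to $w_l=\bar w_l=0$ and average. Using (4) and $\{\bar w_l,w_l\}=i$, we get
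$$\Gamma^\pm_{l,\hbar}(x)=x_l\pm\tfrac\hbar2+O(\hbar|x_l|+\hbar^2)\qquad(l>r).\tag{15}$$

Write $W_l^+=W_l$ and $W_l^-=\bar W_l$. By (8), (10) and Lemmas 1 and 6,
$$\big(\hat H-f_\hbar(x(u)\pm\hbar e_l)\big)W_l^\pm\cdot u\approx0,\qquad\|W_l^\pm\cdot u\|^2=\Gamma_{l,\hbar}^\pm(x(u))\,\|\hat\chi u\|^2+O(\hbar^\infty).\tag{16}$$

Let $u$ be visible, with $x(u)$ within $O(\hbar)$ of $Q$. Since $\|W_l^-\cdot u\|^2\ge0$, formula (15) gives
$$x_l(u)\ge\tfrac\hbar2-O(\hbar^2)\qquad(l>r).\tag{17}$$
So $\Gamma^+_{l,\hbar}(x(u))\ge\hbar/2$ for every $l$. Lemma 7, applied to the normalized vector $W_l^+\cdot u$, gives a visible $u'$ with $x(u')\approx x(u)+\hbar e_l$. In the same way we can step by $-\hbar e_l$, provided $l\le r$ or $x_l(u)\ge\hbar$.

Starting from any visible $u$ with $x(u)\in Q$, move each coordinate monotonically towards $\hbar(N^*+\mu)$. After $O(1/\hbar)$ permitted steps we reach $\mathcal C$. Each step starts from an exact visible eigenfunction, so the errors only add. Therefore
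$$x(u)\approx x_N:=\hbar(N+\lambda(\hbar))\quad\text{for some }N\in\mathbb Z^n,\tag{18}$$
and (17) forces $N\in\mathcal N$.

Let $\mathcal C_N$ be the set of visible $u$ with label $N$, and put $M_N=\sum_{u\in\mathcal C_N}\|\hat\chi u\|^2$. For $N\in\mathcal N$ with $x_N\in\frac12Q$, consider
$$\Sigma=\sum_{u\in\mathcal C_N}\ \sum_{u'\in\mathcal C_{N+e_l}}|\langle W_l\cdot u,u'\rangle|^2.$$
Apply Parseval's identity to each $W_l\cdot u$. By (16), its spectral part at distance more than $\hbar^2$ from $f_\hbar(x_{N+e_l})$ is negligible. The invisible $u'$ contribute in total at most $\sum_{u'}\|\bar W_l\cdot u'\|^2=O(\hbar^4)$, by (10) and (12). Hence
$$\Sigma=\Gamma^+_{l,\hbar}(x_N)M_N+O(\hbar^4).$$
The same argument for the adjoint gives $\Sigma=\Gamma^-_{l,\hbar}(x_{N+e_l})M_{N+e_l}+O(\hbar^4)$.

By (14) and (15), the two coefficients agree up to a negligible error and are at least $\hbar/2$. Thus $M_{N+e_l}=M_N+O(\hbar^3)$. Starting from (13), we conclude that
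$$M_N=1+O(\hbar^2)\qquad(N\in\mathcal N,\ x_N\in\tfrac12Q).\tag{19}$$

### Step 3. The offset

We show that $\lambda(\hbar)\approx\mu$, by a Hellmann–Feynman argument in the parameter $\hbar$.

Let $\hbar'=e^\eta\hbar$ with $|\eta|\le\hbar^{n+4}$. A unitary dilation identifies the operators at parameter $\hbar'$ with the $\hbar$-quantizations of
$$H(e^{\eta/2}z;e^\eta\hbar)=H+\eta\,DH+\eta^2R.$$
Here $DH$ is admissible and $R$ is bounded in $S(\langle z\rangle^{M_0+2})$.

Take $u\in\mathcal C$ and put $E=E_u$, $v_0=\hat\chi u$, $v_1=-\frac i\hbar B\cdot u$. Lemma 6 and (9) give
$$(\hat H-E)v_0\approx0,\qquad(\hat H-E)v_1\approx-[H,B]_*\cdot u,\qquad\big(\widehat{DH}-V_\hbar(E)\big)v_0\approx[H,B]_*\cdot u.$$
The terms linear in $\eta$ therefore cancel in the following expression, and
$$\big\|\big(\hat H+\eta\widehat{DH}+\eta^2\hat R-E-\eta V_\hbar(E)\big)(v_0+\eta v_1)\big\|\le C(\eta^2/\hbar+e^{-c/\hbar}).$$

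The vector $v_0+\eta v_1$ has norm at least $\frac12\hbar^{n+2}$. After the dilation it is still microlocalized in the interior of the region where the cutoffs $\chi$ equal 1 for all $K$. Lemma 7 at parameter $\hbar'$ gives a visible eigenfunction with eigenvalue
$$E'=E+\eta V_\hbar(E)+O\big(\hbar^{-C}(\eta^2+e^{-c/\hbar})\big).$$

Changing $K$ by one changes truncations negligibly. Taylor's formula therefore gives
$$\frac{g_{\hbar'}(E')}{\hbar'}-\frac{g_\hbar(E)}\hbar=\frac\eta\hbar\big(dg\,V+\hbar\partial_\hbar g-g\big)_\hbar(E)+O\big(\hbar^{-C}(\eta^2+e^{-c/\hbar})\big).$$
The first term on the right vanishes by (9). By (18), the left side equals $\lambda(\hbar')-\lambda(\hbar)$ modulo $\mathbb Z^n$ and a negligible error. Both offsets are $\mu+O(\hbar)$, so the nearest integer vector to their difference is zero. Thus
$$|\lambda(\hbar')-\lambda(\hbar)|\le\hbar^{-C}(\eta^2+e^{-c/\hbar}),\tag{20}$$
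with $c,C$ independent of $\eta$.

Divide $[\log(\hbar/2),\log\hbar]$ into equal steps of length comparable to $e^{-c/(2\hbar)}$. Summing (20) gives
$$|\lambda(\hbar)-\lambda(\hbar/2)|=O(\hbar^{-C}e^{-c/(2\hbar)}).$$
Now sum over $\hbar,\hbar/2,\hbar/4,\dots$ and use $\lambda\to\mu$. This proves $\lambda(\hbar)\approx\mu$.

### Step 4. Proof of (a)

Choose $U_0$ with closure in the interior of the image of $\frac12Q$ under $f^{(0)}$, for every component. By (11), each $u\in\mathcal B$ is visible for some $\nu$. By Steps 2 and 3, there is a negligible radius $\delta$ such that the ball of radius $\delta$ about $E^\nu_N$ contains the eigenvalues of all $u\in\mathcal C_N^\nu$. These balls cover the spectrum in $U_0$.

Centres with the same $\nu$ are at least $c\hbar$ apart. So each connected component $Y$ of the union of the balls consists of at most $\kappa$ balls and has negligible diameter.

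If $Y$ meets $U_0$, then (11), (12) and (19) give
$$\#\{u:E_u\in Y\}=\sum_\nu\sum_{E_u\in Y}\|\hat\chi^\nu u\|^2+O(\hbar^\infty)=\#\{(\nu,N):E_N^\nu\in Y\}+O(\hbar^2).$$
The two integers are equal for small $\hbar$. Matching eigenvalues with labels in each such $Y$ proves (a).

### Step 5. Proof of (b)

Repeat the proof of Lemma 1 for $F_m=f(g+\hbar m)$, on the disc $|h|\le\delta/(K+|m|)$. For any fixed $a>0$, it gives
$$|F_m^{(k)}|\le C^{k+1}(k+1+|m|)^k\le C_a^{k+1}k!\,e^{a|m|}.$$
It also gives $(F_m)_\hbar\approx f_\hbar(g_\hbar+\hbar m)$ uniformly for $|m|\le K$, if $\epsilon$ is small.

Take $a$ from Lemma 4. Apply Lemma 6 to the bounded families $e^{a|m|}A_{[m]}$ and $e^{-a|m|}F_m$. By (8),
$$\big(\hat H-f_\hbar(x(u)+\hbar m)\big)A_{[m]}\cdot u\approx0\qquad(|m|\le K).\tag{21}$$
Lemma 4 also gives $\operatorname{Op}(A)\approx\sum_{|m|\le K}\operatorname{Op}(A_{[m]})$.

By the spectral theorem,
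$$\|(e^{it\cdot\hat H/\hbar}-e^{it\cdot E/\hbar})v\|\le|t|\,\hbar^{-1}\|(\hat H-E)v\|.$$
Applied to (21), this proves (2) on each basis vector. Summing over $m$ and over the basis costs only a power of $\hbar^{-1}$. ∎

## 7. Exactness, optimality and smooth symbols

**Proof of Theorem 3.** When $\kappa=1$, Theorem 2(a) shows that the labelled eigenvalues are simple and separated by at least $c\hbar$. Write them as $E_N+d_N$, where $|d_N|\le Ce^{-c/\hbar}$. With $\operatorname{sinc}y=\sin(\pi y)/(\pi y)$, put
$$f^\sharp_\hbar(x)=f_\hbar(x)+\sum_Nd_N\prod_{l=1}^n\operatorname{sinc}\Big(\frac{x_l}\hbar-N_l-\mu_l\Big).$$
This map takes the exact values at the lattice points. The sum has $O(\hbar^{-n})$ terms, and $|\operatorname{sinc}y|\le e^{\pi|\operatorname{Im}y|}$. It is therefore negligible on the fixed strip $\sum_l|\operatorname{Im}x_l|<c/(2\pi)$. By Cauchy's inequality, $f^\sharp_\hbar$ is invertible on a fixed neighbourhood of $x_\circ$.

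Shrink $U_0$ and $\epsilon$ so that the energies in (21) stay well inside the labelled region. Let $u_N$ be the eigenfunction labelled $N$. By (21) and the spectral gaps, $A_{[m]}\cdot u_N$ differs negligibly from a multiple of $u_{N+m}$, or from 0 if $N+m\notin\mathcal N$.

The vector $u_{N+m}$ has exact eigenvalue $f^\sharp_\hbar(\hbar(N+m+\mu))$, and unitary evolution does not increase the error. Summing over $m$ and $N$ gives (2) with an error independent of $t$. ∎

**Proposition 8 (optimality).** *For every $n$ there is a polynomial system satisfying (A)–(C) for which the error in Theorem 2(a) is at least $e^{-C/\hbar}$, and a state moves from one component to another within time $e^{C/\hbar}$.*

Thus only the constant $c$ in Theorem 2 can be improved, and invariance for all times can fail when the fibre is disconnected.

*Proof.* This is the classical double-well effect. It suffices to treat $n=1$ and then adjoin harmonic oscillators. Take $H=p^2+(q^2-1)^2$ and $0<E_\circ<1$. Reflection exchanges the two components, so $f^1_\hbar=f^2_\hbar$. Choose the cutoffs symmetrically.

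By Theorem 2, the eigenvalues form isolated pairs $E\approx\tilde E$. Their real normalized eigenfunctions $u,\tilde u$ have definite parity, since the spectrum is simple. By Lemma 6, $\hat\chi^1u\approx au+b\tilde u$. Symmetry and (11) give $a=\frac12$ and $|b|=\frac12$ modulo $O(\hbar^\infty)$. Equal parities would give $b=-b+O(\hbar^\infty)$. So we may take $u$ even and $\tilde u$ odd.

The Wronskian identity on $[0,\infty)$ gives
$$|E-\tilde E|\ge\hbar^2|u(0)\,\tilde u'(0)|.$$
Both eigenfunctions have most of their mass in $[-2,2]$. Gronwall's inequality for the eigenvalue equation therefore forces $|u(0)|,|\tilde u'(0)|\ge e^{-C/\hbar}$. After increasing $C$, we get $|E-\tilde E|\ge2e^{-C/\hbar}$, although both eigenvalues have the same predicted value.

Finally, the states $(u\pm\tilde u)/\sqrt2$ are localized in opposite wells. They are exchanged, up to a phase, at time $\pi\hbar/|E-\tilde E|$. ∎

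**Proposition 9 (smooth symbols).** *Suppose $H$ is only smooth in $\hbar\in[0,1]$ with values in $S(\langle z\rangle^{M_0})$. Keep the remaining parts of (A) and (B), and let $E_\circ$ be a regular value. Then Theorem 2(a) holds with error $O(\hbar^\infty)$, where $g_\hbar$ is a smooth Borel sum of (1).*

In particular, (1) determines the constants in Karasev's quantization rule to all orders.

*Proof.* The formal identities of §4 hold for smooth coefficients on a real action-angle neighbourhood. There the Fourier series converge coefficientwise in $C^\infty$, and no factorial bounds are needed.

Use fixed cutoffs and Borel sums, and let "negligible" mean $O(\hbar^\infty)$. Lemma 6 is then part of the ordinary symbolic calculus, and Steps 1, 2 and 4 of §6 are unchanged. The right side of (20) becomes $\hbar^{-C}\eta^2+O(\hbar^\infty)$. Steps of length comparable to $\hbar^k$ give $\lambda-\mu=O(\hbar^{k-C})$ for every large $k$. ∎

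## References

[C] L. Charles, *Berezin–Toeplitz operators, a semi-classical approach*, Comm. Math. Phys. 239 (2003).

[CdV1] Y. Colin de Verdière, *Spectre conjoint d'opérateurs pseudo-différentiels qui commutent II*, Math. Z. 171 (1980).

[CdV2] Y. Colin de Verdière, *Bohr–Sommerfeld rules to all orders*, Ann. Henri Poincaré 6 (2005).

[CGL] M. Cargo, A. Gracia-Saz, R. G. Littlejohn, *Multidimensional quantum normal forms, Moyal star product, and torus quantization*, arXiv:math-ph/0507032.

[Ch] A.-M. Charbonnel, *Comportement semi-classique du spectre conjoint d'opérateurs pseudodifférentiels qui commutent*, Asymptotic Anal. 1 (1988).

[DL] A. Deleporte, Y. Le Floch, *Regular Bohr–Sommerfeld rules for non-self-adjoint Berezin–Toeplitz operators and complex Lagrangian states*, arXiv:2504.00965.

[Du] A. Duraffour, *Analytic microlocal Bohr–Sommerfeld expansions*, arXiv:2501.06046.

[GP] S. Graffi, T. Paul, *Convergence of a quantum normal form and an exact quantization formula*, arXiv:1102.0942.

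[HZ] M. Hitrik, M. Zworski, *Overdamped QNM for Schwarzschild black holes*, preprint (2024).

[K] M. V. Karasev, *Quantum geometry and quantum mechanics of integrable systems*, arXiv:0908.2048.

[P] G. Popov, *Invariant tori, effective stability, and quasimodes with exponentially small error terms II*, Ann. Henri Poincaré 1 (2000).

[R] N. Réguer, *Eigenvalues of non self-adjoint Toeplitz operators near an elliptic critical value with analytic regularity*, arXiv:2603.15090.

[S] J. Sjöstrand, *Singularités analytiques microlocales*, Astérisque 95 (1982).

[V1] S. Vũ Ngọc, *Bohr–Sommerfeld conditions for integrable systems with critical manifolds of focus-focus type*, Comm. Pure Appl. Math. 53 (2000).

[V2] S. Vũ Ngọc, *Systèmes intégrables semi-classiques: du local au global*, Panoramas et Synthèses 22, SMF, 2006.

[V3] S. Vũ Ngọc, *WKB for semiclassical operators: How to fly over caustics (and more)*, arXiv:2603.25601.

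[Z] M. Zworski, *Semiclassical Analysis*, AMS, 2012.
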